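\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bE}{\mathbf E}
\newcommand{\1}{\mathbf 1}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\sH}{\mathsf H}
\newcommand{\sD}{\mathsf D}
\newcommand{\sN}{\mathsf N}
\newcommand{\err}{\mathsf e}
\newcommand{\bv}{\mathbf v}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Tmix}{T^{(n)}_{\rm mix}}

\title{Linear mixing time for kinetically constrained spin models without orientation}
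\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the mixing time of kinetically constrained spin models (KCMs) in a box of side $n$ with empty boundary condition. In two dimensions we prove that it is of order $n$ for every update family, oriented or not, as soon as the relaxation time is bounded. This covers the two-spin facilitated Fredrickson--Andersen model at every density. In any dimension we prove linear mixing for all non-cooperative models, such as the one-spin facilitated model, at every density. For the oriented models of Chleboun and Martinelli we prove cutoff in every dimension, with window $O(\sqrt{n\log n})$.
\end{abstract}

\maketitle

\section{Introduction}

In a kinetically constrained spin model (KCM) each site of a lattice is occupied (spin $1$) or empty (spin $0$). With rate one a site refreshes its spin, to $1$ with probability $p$ and to $0$ with probability $q=1-p$, provided that a suitable set of nearby sites is empty. The North-East model asks for the south and west neighbours to be empty. The Fredrickson--Andersen model FA-$j$f asks for any $j$ neighbours. The first constraint is \emph{oriented}, since it only looks into an open half-space, and the second is not.

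KCMs come from the physics of glasses \cite{RS}. Their reversible measure is a product measure, and much is known about the stationary process \cite{CMRT,HT}. Far less is known out of equilibrium, because the dynamics is not attractive and has no uniform logarithmic Sobolev inequality.

Here we consider the mixing time in a box of side $n$. For a class of oriented models with bounded relaxation time, Chleboun and Martinelli \cite{CM} placed it between $cn$ and $Cn\log n$. Chleboun \cite{C} recently removed the logarithm for all oriented update families (see \cite{CFM} for the East model). For the planar North-East model, Lin and Smith \cite{LS} then proved cutoff with window $O(n^{3/4}\log^{1/4}n)$, together with the shape conjecture of Kordzakhia and Lalley. They also announced concentration of the front on scale $n^{1/2+\varepsilon}$ for $q$ close to one.

These arguments rest on orientation, which lets a half-space evolve autonomously. Linear mixing is conjectured to hold without it, throughout the ergodic regime \cite[Conjecture 7.30]{HT}. Hartarsky and F.~Toninelli \cite{HfT} proved this for $q$ close to one. For general $q$ it was open even for FA-1f in dimension $d\ge2$ \cite[Section 1.1]{MST}.

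In this paper we prove that in two dimensions a bounded relaxation time implies linear mixing for \emph{every} KCM. For non-cooperative models we prove linear mixing in all dimensions. We also prove cutoff for the whole class of \cite{CM}, with window $O(\sqrt{n\log n})$.

Our substitute for orientation is that relative entropy enters a region in equilibrium at most diffusively. Estimates of this kind originate in the work of Holley and Stroock \cite{HS} and Fritz \cite{F}, and the method of \cite{HS} was applied to stationary measures of KCMs in \cite{MST}. We then show that equilibrium spreads faster than that. In the plane the two effects are of the same order, and we separate them with a modified entropy that gains a logarithmic factor. The last step is a stability argument in the spirit of Toom \cite{T}, as in \cite{HfT}. We carry it out with the sparse error method of \cite{G,DRS}.

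\section{Models and Results}

\subsection{Setting and notation}
Let $\Lambda=\Lambda_n=\{1,\dots,n\}^d$ and $\Omega_n=\{0,1\}^{\Lambda}$. Spins outside $\Lambda$ are frozen to $0$. Fix $p\in(0,1)$, and let $\pi$ be the product Bernoulli$(p)$ measure on $\Omega_n$. We write $\pi_A$ and $\Var_A$ for the mean and variance with respect to the spins in $A\cap\Lambda$, the others being fixed. We write $\pi(g;E)=\pi(g\1_E)$.

\begin{definition}[constraints]\label{def:c}
\emph{(i)} An \emph{update family} $\cU$ is a finite non-empty collection of finite non-empty subsets of $\Z^d\setminus\{0\}$. Its constraint $c_x(\sigma)$ is the indicator that $x+U$ is empty for some $U\in\cU$. A flip at $x$ is \emph{legal} if $c_x=1$. The family is \emph{non-cooperative} if there are a finite $Y\ne\emptyset$ and $\bv\in\Z^d\setminus\{0\}$ such that, starting on $\Z^d$ with zeros only on $Y$, finitely many legal flips can empty $Y+\bv$.

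\emph{(ii)} The \emph{oriented single-rule constraints} of \cite{CM} are $c_x(\sigma)=\prod_{y\in\cC_x}(1-\sigma_y)$. Here $\cC_x$ is an arbitrary subset of $\Lambda\cap(x-\{0,1\}^d)\setminus\{x\}$, non-empty unless $x=(1,\dots,1)$.
\end{definition}

FA-1f is non-cooperative, while FA-2f and the North-East model are not. The constraints in (ii) need not be translation invariant.

\subsection{KCMs and main results}
Each site carries a rate one Poisson clock and a sequence of Bernoulli$(p)$ coins, all independent. A ring at $x$ is \emph{legal} if $c_x=1$ at that moment, and then the spin at $x$ takes the value of the corresponding coin. The generator $\cL g=\sum_{x\in\Lambda}c_x(\pi_xg-g)$ is self-adjoint in $L^2(\pi)$. We set
\[
\cD_x(g)=\pi(c_x\Var_xg),\qquad \cD_A(g)=\sum_{x\in A\cap\Lambda}\cD_x(g),
\]
and denote by $\nu_t$ the law at time $t$ of the process started from $\nu$.

\begin{definition}[spectral gap and mixing time]
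For $\varepsilon\in(0,1)$ let
\[
\lambda^{(n)}=\inf_{g\neq{\rm const}}\frac{\cD_\Lambda(g)}{\Var_\Lambda g},\qquad
\Tmix(\varepsilon)=\inf\{t:\ \sup_\nu\|\nu_t-\pi\|_{\rm TV}\le\varepsilon\}.
\]
\end{definition}

\begin{remark}
For an update family, $\inf_n\lambda^{(n)}>0$ whenever $q$ exceeds a threshold $\tilde q_c$ \cite{CMRT,H21}. This threshold is zero for all critical and supercritical families, FA-2f among them. It equals the ergodicity threshold $q_c$ for these families and for oriented ones, and the equality is conjectured in general. See \cite[Section 3]{HfT} for references.
\end{remark}

We can now state our results.

\begin{theorem}\label{th:main}
Let $\cU$ be an update family and $p\in(0,1)$. Assume that either
\begin{itemize}
\item[(a)] $d=2$ and $\inf_n\lambda^{(n)}>0$, or
\item[(b)] $d\ge1$ and $\cU$ is non-cooperative.
\end{itemize}
Then there is $C=C(\cU,p)$ such that, for every $\varepsilon\in(0,1)$ and all large $n$,
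\[
n/C\le\Tmix(\varepsilon)\le Cn.
\]
\end{theorem}

\begin{theorem}\label{th:cutoff}
Consider oriented single-rule constraints in any dimension, with $\lambda=\inf_n\lambda^{(n)}>0$. Let $\tau_n$ be the first time at which every site has had a legal ring, starting from all ones. Then for $n\ge2$
\[
n\le\bbE\tau_n\le Cn,\qquad \Var\tau_n\le Cn\log n,\qquad
|\Tmix(\varepsilon)-\bbE\tau_n|\le C_\varepsilon\sqrt{n\log n}.
\]
Here $C$ depends only on $d,p,\lambda$, and $C_\varepsilon$ depends also on $\varepsilon$.
\end{theorem}

\begin{remark}
Theorem \ref{th:main} settles the planar case of the linear mixing conjecture for every family with $\tilde q_c=q_c$. It does not cover models in $d\ge3$ that are both cooperative and non-oriented. We do not claim that the window in Theorem \ref{th:cutoff} is optimal: for $d=1$ it is $O(\sqrt n)$ \cite{GLM}.
\end{remark}

\section{Proof of Theorem \ref{th:main}}

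Positive constants $c,C$ may change from line to line. They depend on the model, but not on $n$, on the initial law, or on the scales introduced below.

A given sequence of $k$ sites rings in order within time $t$ with probability at most $(et/k)^k$. Summing over sequences gives the usual \emph{finite speed of propagation}. If $r\ge Ct$, the evolution at $x$ up to time $t$ is determined by the initial spins, clocks and coins within distance $r$ of $x$, outside an event of probability $Ce^{-cr}$ that depends only on those clocks.

\begin{proof}[Proof of the lower bound]
Start from all ones. At time $cn$ the central cube of side $n/2$ is still fully occupied with probability $1-o(1)$. Under $\pi$ this has probability $o(1)$.
\end{proof}

For the upper bound we follow the relative entropy of marginals of $\nu_t$. Its derivative is bounded in Lemma \ref{lem:flux}, which quickly gives case (b). In case (a) we prove that a region in equilibrium is stable for a long time (Lemma \ref{lem:stable}) and grows during that time (Proposition \ref{prop:growth}). We then iterate these two statements.

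\subsection{Equilibrium estimates}
The first lemma is a variant of \cite[Proposition 3.2 and Lemma 3.3]{C}. It holds for both kinds of constraints in Definition \ref{def:c}.

\begin{lemma}\label{lem:rings}
Assume $\inf_n\lambda^{(n)}>0$. Let $\theta$ be the first time by which legal rings have occurred at $x_1,\dots,x_k$, in this order. Then $\bbP_\pi(\theta>t)\le C^ke^{-ct}$.
\end{lemma}

\begin{proof}
The process killed at the first legal ring $\theta_x$ at $x$ has generator $\cL-c_x\pi_x$. We have $\pi(c_x)\pi(g)^2\le2\pi(c_x(\pi_xg)^2)+2\Var_\Lambda g$. With the spectral gap this gives $c_x\pi_x-\cL\ge2c$ for some $c>0$. Hence the operator
\[
g\mapsto\bbE_\cdot\big[e^{c\theta_x}g(\sigma(\theta_x))\big]=(c_x\pi_x-\cL-c)^{-1}c_x\pi_xg
\]
has norm at most $1/c$ on $L^2(\pi)$. By the strong Markov property, $\bbE_\pi e^{c\theta}\le c^{-k}$.
\end{proof}

The next lemma is a case of the constrained Poincar\'e inequality of Martinelli and C.~Toninelli \cite{MT}.

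\begin{lemma}\label{lem:MT}
Let finitely many disjoint sets of sites be indexed by an acyclic directed graph $F$, in which each vertex has at most three parents and three children. Suppose each set is \emph{good} with probability at least $47/48$, depending only on its own spins. Let $\hat c_z$ be the indicator that all parents of $z$ are good. Then $\Var_Fg\le4\sum_{z\in F}\pi_F(\hat c_z\Var_zg)$.
\end{lemma}

\begin{proof}
Order $F$ so that parents come first. Let $E_z$ be the set of vertices before $z$, and $P_z$ the set of its parents. Then $\Var_Fg=\sum_z\pi_F\Var_z(\pi_{E_z}g)$. Split $g=\hat c_zg+(1-\hat c_z)g$ in each term. By Cauchy--Schwarz,
\[
\Var_Fg\le2\sum_z\pi_F(\hat c_z\Var_zg)+\frac18\sum_z\pi_F\Var_z(\pi_{E_z\setminus P_z}g).
\]
In the orthogonal (Hoeffding) decomposition $g=\sum_{S\subset F}g_S$, the component $g_S$ contributes to the last sum only when $z$ is the first element of $S$ or one of its children. So that sum is at most $4\Var_Fg$.
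\end{proof}

We also use the elementary path bound. Let $Q\subset W$, and let $E$ be an event that does not depend on the spins in $Q$. Suppose that any two configurations in $E$ which agree outside $Q$ are joined by legal flips in $W$. Then
\begin{equation}\label{eq:path}
\pi(\Var_Qg;E)\le C(p,|W|)\,\cD_W(g).
\end{equation}
Note that the constraints are decreasing, so flips $0\to1$ are never needed to empty a set.

\subsection{The entropy of a marginal}
Let $f=\nu_t/\pi$, and for $A\subset\Lambda$ let $f_A=\pi_{\Lambda\setminus A}f$ be the density of the marginal on $A$. In both cases of the theorem the chain is irreducible, so $f>0$ for $t>0$.

Call $a:(0,\infty)\to(0,\infty)$ a \emph{weight} if it is bounded and non-increasing, and $v^{1/4}a(v)$ is non-decreasing. Define $\varphi_a$ by $\varphi_a''(v)=a(v)/v$ and $\varphi_a(1)=\varphi_a'(1)=0$. Let $N_x\subset\Lambda$ consist of $x$ and the sites on which $c_x$ depends, and let $A^\circ=\{x\in A:N_x\subset A\}$. Set
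\[
H^a(A)=\pi(\varphi_a(f_A)),\qquad D^a(A)=\cD_{A^\circ}\big(\sqrt{f_A\,a(f_A)}\big).
\]
We define $\varphi_{a^2}$ and $H^{a^2}$ in the same way. For $a\equiv1$ we drop the superscript, so that $H(A)$ is the usual relative entropy. By Jensen's inequality all these entropies are non-negative and increasing in $A$.

Let $B\subset A\subset A'$, and let $\chi\ge0$ depend only on the spins in $A\setminus B$. Then
\begin{align}
\pi\big(\chi\Var_B\sqrt{f_A}\big)&\le\pi\big(\chi\Var_B\sqrt{f_{A'}}\big),\label{eq:mono}\\
\pi\big(\chi\,[\varphi_1(f_A)-\varphi_1(f_{A\setminus B})]\big)&\le C\sum_{x\in B}\pi\big(\chi\Var_x\sqrt{f_A}\big).\label{eq:lsi}
\end{align}
The first inequality is the joint convexity of $(\sqrt u-\sqrt v)^2$, and it shows that $D(A)$ is increasing in $A$. The second is the logarithmic Sobolev inequality for the product measure $\pi_B$ \cite{SC}.

For $x\in A$, let $u\ge v$ be the two values taken by $f_A$ as the spin at $x$ varies, and put
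\[
I^a_x(A)=pq\,\pi\big(a(u)^2(\sqrt u-\sqrt v)^2\big).
\]
For $a\equiv1$ this is $\pi(\Var_x\sqrt{f_A})$.

\begin{lemma}[Entropy flux]\label{lem:flux}
For every weight $a$ and $t>0$,
\begin{equation}\label{eq:flux}
\frac d{dt}H^a(A)\le-4D^a(A)+4\sum_{x\in A\setminus A^\circ}\Big(\cD_x\big(\sqrt{f_{A\cup N_x}}\big)\,I_x^a(A)\Big)^{1/2}.
\end{equation}
Moreover, for $x\in A$ and $y\ne x$, with $C$ depending only on $p$,
\begin{equation}\label{eq:I}
I_x^a(A\setminus y)\le CI_x^a(A),\qquad I_x^a(A)\le2\big(H^{a^2}(A)-H^{a^2}(A\setminus x)\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\nabla_x$ denote the difference between the values at $\sigma_x=1$ and $\sigma_x=0$. Since $\partial_tf=\cL f$,
\[
\frac d{dt}H^a(A)=-\sum_{x\in A}pq\,\pi\big(c_x\,\nabla_xf_{A\cup N_x}\,\nabla_x\varphi_a'(f_A)\big).
\]
Put $\Delta=\varphi_a'(u)-\varphi_a'(v)$. The derivative of $\sqrt{wa(w)}$ lies between $0$ and $\frac12\sqrt{a(w)/w}$. Therefore
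\[
(u-v)\Delta\ge\Big(\int_v^u\sqrt{a(w)/w}\,dw\Big)^2\ge4\big(\sqrt{ua(u)}-\sqrt{va(v)}\big)^2,
\]
which takes care of $x\in A^\circ$.

For $x\in A\setminus A^\circ$, let $u',v'$ be the values of $f_{A\cup N_x}$ at the spins at $x$ that give $u,v$. Then $v'-u'\le2\sqrt{v'}\,|\sqrt{u'}-\sqrt{v'}|$ and $\pi(v'\Delta^2)=\pi(v\Delta^2)$. Since $a(w)\le a(u)\sqrt{u/w}$ for $w\le u$, we also have $\sqrt v\,\Delta\le2a(u)(\sqrt u-\sqrt v)$. Cauchy--Schwarz now gives \eqref{eq:flux}.

Next, $I_x^a(A)$ lies between $1/4$ and $1$ times $pq\,\pi((u-v)^2\varphi''_{a^2}(u))$. As $\varphi_{a^2}''$ is decreasing, Taylor's formula gives the second bound in \eqref{eq:I}. For the first, let $\alpha=\min(p,q)$. We have $(\nabla_x\pi_yf_A)^2\le\pi_y((\nabla_xf_A)^2)$. The larger value of $\pi_yf_A$ is at least $\alpha u$ for either spin at $y$, and $\varphi''_{a^2}(\alpha u)\le\alpha^{-3/2}\varphi''_{a^2}(u)$.
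\end{proof}

\subsection{Non-cooperative models}
\begin{proof}[Proof of the upper bound in case (b)]
We may assume that $0\in Y$. Replacing $\bv$ by a multiple, we may also assume that the sets $Y+i\bv$ are disjoint. Fix $x\in\Lambda$. Group the sets $x+Y-i\bv$, $i\ge0$, into consecutive groups $Q_0,Q_1,\dots$ of $b$ sets each, and let $Q_{j+1}$ be the parent of $Q_j$. A group is good if one of its sets is empty. This has probability at least $47/48$ for a large constant $b$, and groups outside $\Lambda$ are always good. A good group can empty its child by flips within bounded distance, whatever the other spins are. Lemma \ref{lem:MT} and \eqref{eq:path} give
\begin{equation}\label{eq:tube}
\pi(\Var_xg)\le C\cD_{W_x}(g),
\end{equation}
where $W_x$ is the set of sites of $\Lambda$ within distance $C$ of the ray $x-\mathbb R_+\bv$.

Let $A_k=\{x\in\Lambda:x\cdot\bv<k+\min_{y\in\Lambda}y\cdot\bv\}$ and $\partial_k=A_k\setminus A_{k-r}$. The constant $r$ is chosen so large that $W_x\subset A_{k+r}^\circ$ for all $k$ and $x\in A_k$. In particular $A_k\setminus A_k^\circ\subset\partial_k$. For $L\ge1$ put
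\begin{align*}
G&=\sum_{k\ge1}e^{-k/L}H(A_k),& V&=\sum_{k\ge1}e^{-k/L}\sum_{x\in\partial_k}\pi\big(\Var_x\sqrt{f_{A_k}}\big),\\
N&=\sum_{k\ge1}e^{-k/L}D(A_k),& E&=\sum_{k\ge1}e^{-k/L}\sum_{x\in\partial_k}\cD_x\big(\sqrt{f_{A_{k+r}}}\big).
\end{align*}
A site belongs to boundedly many of the tubes $W_x$, $x\in\partial_k$. So \eqref{eq:mono} and \eqref{eq:tube} give $V\le CN$. Summation by parts and \eqref{eq:lsi} give $G\le CLV$.

A site $x\in A_k\setminus A_{k-1}$ contributes at most $re^{-k/L}\cD_x(\sqrt{f_{A_{k+2r}}})$ to $E$. It contributes at least $cL$ times as much to $N$. Hence $E\le CN/L$, and by \eqref{eq:flux}
\[
G'\le-4N+4\sqrt{EV}\le-N\le-cG/L
\]
for a large constant $L$. Since $A_k=\Lambda$ for $k\ge Cn$, we get $H(\Lambda)\le e^{Cn-ct}$ at time $t$. Pinsker's inequality concludes the proof.
\end{proof}

\subsection{Blocks}
For the rest of this section we assume (a). We compare the model with an oriented one on a lattice of blocks, in the manner of \cite{CMRT,H21}. The comparison concerns Dirichlet forms only.

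Some $U\in\cU$ lies in an open half-plane through the origin. Otherwise every $U$ has $0$ in its convex hull, so there is a non-trivial closed walk with steps in $U$. The Minkowski sum $X$ of the ranges of these walks meets $x+U$ for all $x\in X$ and $U\in\cU$. An occupied translate of $X$ is then frozen, which contradicts (a).

Fix such a $U$, and linearly independent linear forms $\xi_1,\xi_2$ with $-C_0\le\xi_i\le-1$ on $U$. For $z\in\Z^2$ define the \emph{block}
\[
Q_z=\{x\in\Z^2:\ \xi_i(x)-bz_i\in[0,b),\ i=1,2\}.
\]
Its \emph{core} is defined in the same way with $[\sqrt b,b-\sqrt b]$ in place of $[0,b)$. A block is \emph{good} if its core can be emptied by flips inside the block that are legal when all spins outside the block are treated as ones. Otherwise it is \emph{bad}. Blocks disjoint from $\Lambda$ are good. We identify a set of blocks with the sites of $\Lambda$ that it covers.

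By Lemma \ref{lem:rings}, the stationary process in a square of side $s$ has a legal ring at its centre before time $cs$, except with probability $Ce^{-c's}$. By finite speed of propagation the same holds with occupied boundary condition. So a block is bad with probability at most $Cb^2e^{-c\sqrt b}$, and the frozen zeros outside $\Lambda$ only lower this probability. We fix $b$ so large that this is at most $1/48$, and that each $N_x$ lies in the block of $x$ and the eight surrounding blocks.

The \emph{parents} of $z$ are $z-(1,0)$, $z-(0,1)$ and $z-(1,1)$. Let $\hat c_z$ be the indicator that they are all good. For $b$ large,
\begin{equation}\label{eq:block}
\pi(\hat c_z\Var_zg)\le C\cD_{z-\{0,1\}^2}(g).
\end{equation}
To see this take $z=0$, and follow any walk from $Q_0$ with steps in $U$ until $\min(\xi_1,\xi_2)\le-\sqrt b$. Say that $\xi_1$ attains the minimum. Within $2\sqrt b+1$ further steps $|\xi_2|$ lies in $[\sqrt b,b-\sqrt b]$, while still $\xi_1\ge-C\sqrt b$. Thus the walk meets the core of a parent before it leaves the four blocks. If $\hat c_0=1$, we can empty the three cores. We can then empty, in increasing order of $\xi_1$, all sites visited by such walks before they meet one of these cores. The result does not depend on the initial spins in $Q_0$, so \eqref{eq:path} applies.

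A \emph{downward path} is a sequence of blocks in which each is a parent of the previous one. A \emph{bad path from $z$} is a downward path of bad blocks that starts at a parent of $z$. Let $\rho_z$ be the largest number of blocks in such a path. It does not depend on the spins in $Q_z$. If $\rho_z\ge1$, then some parent $y$ has $\rho_y=\rho_z-1$.

Let $L$ be a large integer, to be fixed independently of $n$, and set
\[
\ell=\lfloor L^{1/4}\rfloor,\qquad\kappa=\lceil\log^2L\rceil,\qquad R=\kappa L.
\]
We say that $z$ is \emph{stuck} if $\rho_z\ge\ell$, and that it is a \emph{tip} if $\rho_z=\ell$. Note that $\pi(z\text{ is stuck})\le16^{-\ell}$.

\begin{lemma}\label{lem:hardy}
Let $x\in Q_z\cap\Lambda$, let $w\ge0$ be an integer, let $V$ be a finite set of blocks, and put $V^+=V-[0,\ell+1]^2$. For every function $g$,
\begin{align}
\pi(\Var_xg;\rho_z\le w)&\le C\cD_{z-[0,w+1]^2}(g),\label{eq:H1}\\
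\pi(\Var_Vg)&\le C\cD_{V^+}(g)+\pi(g^2;V\text{ contains a stuck block}),\label{eq:H2}\\
\pi(g^2;V\text{ contains a tip})&\le C\cD_{V^+}(g)+2|V|16^{-\ell}\pi(g^2).\label{eq:H3}
\end{align}
\end{lemma}

\begin{proof}
For a finite set $W$ of blocks, let $F=F(\sigma)$ be the set of $y\in W$ such that all bad paths from $y$ stay in $W$. A parent of a block of $F$ is either good or in $F$. A bad path that ends outside $W$ avoids $F$. These two facts show that changing spins in $F$ does not change $F$. Hence $\Pi g(\sigma)=\pi_{F(\sigma)}g(\sigma)$ is a conditional expectation. Applying Lemma \ref{lem:MT} conditionally, and then \eqref{eq:block}, we get
\[
\pi\big((g-\Pi g)^2\big)\le C\cD_{W-\{0,1\}^2}(g).
\]
For \eqref{eq:H1} take $W=z-[0,w]^2$. If $\rho_z\le w$ then $z\in F$, so $\Var_xg\le\pi_x((g-\Pi g)^2)$.

For the other two bounds take $W=V-[0,\ell]^2$. The function $\1_{\{V\subset F\}}\Pi g$ does not depend on the spins in $V$, and $V\subset F$ unless $V$ contains a stuck block. This gives \eqref{eq:H2}. A tip in $V$ lies in $F$, together with a bad path of length $\ell$. So the event $E$ in \eqref{eq:H3} satisfies $\Pi\1_E\le|V|16^{-\ell}$, and we conclude using $g^2\le2(g-\Pi g)^2+2(\Pi g)^2$.
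\end{proof}

\subsection{Entropy spreads diffusively}
Define the \emph{level} $[z]=z_1+z_2$, the norm $\|z\|=2|z_1+z_2|+|z_1-z_2|$, and
\[
B(o,s)=\{z:\|z-o\|\le s\},\qquad B^-(o,s)=\{z\in B(o,s):[z]\le[o]\}.
\]
We will average \eqref{eq:flux} over balls whose sites are added one at a time in a random order. This makes the terms $I_x^a$ telescope.

Fix a block $o$. For $x\in Q_z\cap\Lambda$ let $h_x=\|z-o\|$ and $s_x=h_x+\zeta_x$. The $\zeta_x$ are independent mean one exponential variables, with law $\mathbf P$ and expectation $\bE$. Let $A_s=\{x:s_x\le s\}$. For large $L$,
\begin{equation}\label{eq:sand}
A_s\subset B(o,s)\quad\text{for all }s,\qquad \mathbf P\big(B(o,s)\subset A_{s+\ell}\big)\ge\tfrac12\quad\text{for }s\le L^2.
\end{equation}
For $K\ge4$ put
\[
\sH^a=\frac1K\int_0^\infty e^{-s/K}\,\bE H^a(A_s)\,ds,\qquad
\sD^a=\frac1K\int_0^\infty e^{-s/K}\,\bE D^a(A_s)\,ds.
\]

\begin{lemma}\label{lem:diff}
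With $C$ independent of $K$ and of the weight $a$,
\[
\frac d{dt}\sH^a\le-4\sD^a+\frac CK\sqrt{\sD\,\sH^{a^2}}.
\]
In particular $\frac d{dt}\sH\le-3\sD+CK^{-2}\sH$.
\end{lemma}

\begin{proof}
Let $S_x=\max_{y\in N_x}s_y$ and $d_x=\cD_x(\sqrt{f_{A_{S_x}}})$. We have $x\in A_s\setminus A_s^\circ$ exactly when $s_x\le s<S_x$. By \eqref{eq:mono} and Cauchy--Schwarz, the average of the last term in \eqref{eq:flux} is at most $\frac4K\sqrt{J_1J_2}$, where
\[
J_1=\bE\sum_x\int_{s_x}^{S_x}e^{-s/K-(S_x-s)/2}\,d_x\,ds,\qquad
J_2=\bE\sum_x\int_{s_x}^{S_x}e^{-s/K+(S_x-s)/2}\,I_x^a(A_s)\,ds.
\]
By \eqref{eq:mono} again, $J_1\le4\bE\sum_xe^{-S_x/K}d_x\le4\sD$.

In $J_2$ we bound $\1_{\{S_x>s\}}e^{(S_x-s)/2}$ by the sum of $\1_{\{s_y>s\}}e^{(s_y-s)/2}$ over $y\in N_x\setminus x$. Each such term has mean at most $2e^{h_y-s}\le Ce^{h_x-s}$. When $s_x\le s<s_y$ we have $A_s=(A_s\cup x)\setminus y$, and the latter set is independent of $s_x$ and $s_y$. So \eqref{eq:I} gives
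\[
J_2\le C\int_0^\infty e^{-s/K}\sum_x\1_{\{s\ge h_x\}}e^{h_x-s}\,\bE\big[H^{a^2}(A_s\cup x)-H^{a^2}(A_s\setminus x)\big]ds.
\]
By Russo's formula the sum equals $\frac d{ds}\bE H^{a^2}(A_s)$. Integrating by parts, $J_2\le C\sH^{a^2}$.
\end{proof}

\begin{lemma}[Stability]\label{lem:stable}
There is $\gamma\in(0,1)$ such that the following holds for large $L$, with $T=\gamma^2\kappa L^2$. If $\nu$ and $\pi$ have the same marginal on $B(o,R)$, then
\[
\bbP_\nu(o\text{ is stuck at some time }t\le T)\le e^{-901\kappa}.
\]
\end{lemma}

\begin{proof}
Take $K=\gamma L$. Initially $H(A_s)=0$ for $s\le R$, so $\sH\le CR^2e^{-\kappa/\gamma}$. By Lemma \ref{lem:diff}, $\sH\le CR^2e^{C\kappa-\kappa/\gamma}$ up to time $T+1$, with $C$ independent of $\gamma$. By \eqref{eq:sand}, $H(B(o,4\ell))\le4\sH$. For small $\gamma$, Pinsker's inequality then gives
\[
\nu_t(o\text{ is stuck})\le16^{-\ell}+2\sqrt{\sH}\le e^{-902\kappa},\qquad t\le T+1.
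\]
Once stuck, $o$ remains so until one of $C\ell^2$ clocks rings. So the probability in the statement is at most $C\ell^2\int_0^{T+1}\nu_t(o\text{ is stuck})\,dt$.
\end{proof}

\subsection{Growth of the equilibrium region}
We keep this $\gamma$ and $T$. A stuck region of diameter $L$ may hold entropy of order $L^2$ and have a single tip, where entropy is dissipated at a rate of order one. The two terms $\sD$ and $L^{-2}\sH$ are then comparable. We resolve this with a weight of order $L/\sqrt{\log f_A}$. For a ball that reaches distance $r$ beyond the nearest tip, $\log f_A$ is at most of order $r^2$, so the weight is at least of order $L/r$. Averaging over $r$, the dissipation gains a factor $\log L$, while the flux gains only $\sqrt{\log L}$.

\begin{proposition}[Growth]\label{prop:growth}
Let $L$ be large, let $o$ be a block and let $\bar R\in\{R,201R\}$. Let $\cG$ be the event that $B^-(o,20\bar R)$ contains no stuck block. If $\nu_t(\cG^c)\le e^{-4\bar R/L}$ for all $t\le T$, then $H(B(o,\bar R))\le e^{-\kappa}$ at time $T$.
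\end{proposition}

\begin{proof}
Put $m=\log L$, and write $\err$ for any quantity bounded by $L^Ce^{-4\bar R/L}$. This includes $L^Ce^{-c\ell}$. We use the weight
\[
a(v)=L\,(L+y)^{-1/2}e^{-y/L^2},\qquad y=\max(\log v,0).
\]
It satisfies
\begin{equation}\label{eq:a}
a^2\le L,\qquad\int_1^\infty a(v)\frac{dv}v\le CL^2,\qquad\int_1^\infty a(v)^2\frac{dv}v\le CL^2m.
\end{equation}
For integers $|j|\le4\bar R/L$ let $o_j=o+jL(1,-1)$. Let $\sH_j^a,\sD_j^a$ be the averages above with centre $o_j$ and $K=L$. Let $k_j\le\infty$ be the distance from $o_j$ to the nearest stuck block, and put $Z_j=\nu_t(e^{-k_j/L})$. In Steps 1--3 the time $t\in(0,T]$ is fixed, and $B_s=B(o_j,s)$.

By \eqref{eq:sand} and the monotonicity of $D$,
\begin{equation}\label{eq:D}
\sum_{0\le i\le6\bar R/L}e^{-i}D(B_{iL})\le C\sD_j.
\end{equation}
Above level $[o]$, passing to a parent lowers the distance to $o_j$ by at least one. Following stuck parents therefore shows that, on $\cG$,
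\begin{equation}\label{eq:rho}
\rho_z\le\ell+(\|z-o_j\|-k_j)_+\qquad\text{for all }z\in B_{5\bar R}.
\end{equation}
In particular, on $\cG\cap\{k_j\le5\bar R\}$ a nearest stuck block is a tip.

\medskip\noindent\emph{Step 1: upper bounds on the entropies.} The range $s>4\bar R$ contributes only $\err$ to $\sH_j$, $\sH_j^a$ and $\sH_j^{a^2}$. By \eqref{eq:lsi}, \eqref{eq:mono} and \eqref{eq:H1} with $w=\ell$,
\[
H(B_s)\le C\ell^2D(B_{s+L})+C\sum_{z\in B_s}\nu_t(z\text{ is stuck}).
\]
Thus $\sH_j\le C\ell^2\sD_j+C\sum_ze^{-\|z-o_j\|/L}\nu_t(z\text{ is stuck})+\err$.

To sum over $j$, use coordinates with $o=0$, and say that $z$ is in column $i$ if $|z_1-z_2-2iL|\le L$. For such $z$ we have $\sum_je^{-|j|-\|z-o_j\|/L}\le Ce^{-|i|-2|[z]|/L}$. Columns with $|i|>4\bar R/L$ contribute $\err$. In the other columns each level has at most $L+1$ blocks, and a stuck block has $2|[z]|\ge k_i-L$. Hence
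\begin{equation}\label{eq:S1}
\sum_je^{-|j|}\sH_j\le C\sum_je^{-|j|}\big(\ell^2\sD_j+L^2Z_j\big)+\err.
\end{equation}

Considering $v\le4$ and $v>4$ separately, \eqref{eq:a} gives $\varphi_a(v)\le CL^2(\sqrt v-1)^2$ and $\varphi_{a^2}(v)\le CL^2m(\sqrt v-1)^2$. By \eqref{eq:mono} and \eqref{eq:H2},
\[
\pi\big((\sqrt{f_{B_s}}-1)^2\big)\le2\Var_{B_s}\sqrt{f_{B_s}}\le CD(B_{s+L})+2\nu_t(k_j\le s).
\]
Averaging over $s$, we obtain
\begin{equation}\label{eq:S2}
\sH_j^a\le CL^2(\sD_j+Z_j)+\err,\qquad\sH_j^{a^2}\le CL^2m(\sD_j+Z_j)+\err.
\end{equation}

\medskip\noindent\emph{Step 2: the density just beyond the nearest tip.} Let $r$ be a power of two in $[L^{1/2},L^{3/4}]$, and let $\tau=\tau_r=\min(k_j+r,5\bar R)$. Since $r\ge4\ell$, this is a stopping time for the filtration generated by the spins in $B_s$, $s=0,1,\dots$. Let $f_\tau$ equal $f_{B_s}$ on $\{\tau=s\}$. As $\varphi_1\ge0$, summation by parts and \eqref{eq:lsi} give
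\begin{align*}
\pi\big(e^{-\tau/L}\varphi_1(f_\tau)\big)
&\le\sum_{s=0}^{5\bar R}e^{-s/L}\,\pi\big(\varphi_1(f_{B_s})-\varphi_1(f_{B_{s-1}});\tau\ge s\big)\\
&\le C\sum_{s=0}^{5\bar R}e^{-s/L}\sum_{x\in B_s\setminus B_{s-1}}\pi\big(\Var_x\sqrt{f_{B_s}};\tau\ge s\big).
\end{align*}
For $iL\le s<(i+1)L$ replace $f_{B_s}$ by $f_{B_{(i+2)L}}$, using \eqref{eq:mono}. Let $z$ be the block of $x$. The event $\{\tau\ge s,\rho_z>2r\}$ depends only on the spins in $B_{(i+2)L}\setminus x$, and by \eqref{eq:rho} it is contained in $\cG^c$. So it contributes at most $\nu_t(\cG^c)$ to each term. On $\{\rho_z\le2r\}$ we apply \eqref{eq:H1}, which uses each block at most $Cr^2$ times. By \eqref{eq:D},
\[
\pi\big(e^{-\tau/L}\varphi_1(f_\tau)\big)\le Cr^2\sD_j+\err.
\]
Put $M=m^{1/3}$. Since $\varphi_1(v)\ge v(\log v-1)$, Markov's inequality gives
\begin{equation}\label{eq:markov}
\nu_t\big(e^{-k_j/L};\ k_j\le4\bar R,\ \log f_{\tau_r}\le Mr^2\big)\ge Z_j-C\sD_j/M-\err.
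\end{equation}

\medskip\noindent\emph{Step 3: a lower bound on the dissipation.} Fix a real $s\le5\bar R$ and a realisation of $A_s$ that contains $B_{s-\ell}$. Apply \eqref{eq:H3} with $V=B_{s-10\ell}$ and $g^2=f_{A_s}a(f_{A_s})$. By \eqref{eq:rho},
\[
D^a(A_s)\ge c\,\nu_t\big(a(f_{A_s});k_j\le s-10\ell\big)-\err\ge c\sum_r\nu_t\big(a(f_{A_s});E_{s,r}\big)-\err.
\]
Here $r$ is as in Step 2, and the events $E_{s,r}=\{k_j\le4\bar R,\ r/2<s-k_j\le r\}$ are disjoint.

On $E_{s,r}$ we have $A_s\subset B_{\tau_r}$. So the event $E'=E_{s,r}\cap\{f_{A_s}>e^Lf_{\tau_r}\}$ is determined at time $\tau_r$, and $\nu_t(E')=\pi(f_{\tau_r};E')\le e^{-L}$. Also $a(v)\ge cL/(r\sqrt M)$ when $\log v\le Mr^2+L$. Therefore
\[
D^a(A_s)\ge c\sum_r\frac L{r\sqrt M}\,\nu_t\big(E_{s,r}\cap\{\log f_{\tau_r}\le Mr^2\}\big)-\err.
\]
Average over $A_s$ using \eqref{eq:sand}, and integrate against $L^{-1}e^{-s/L}ds$. Each $r$ then contributes at least $cM^{-1/2}$ times the left side of \eqref{eq:markov}. There are at least $cm$ values of $r$, so
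\begin{equation}\label{eq:S3}
Z_j\le\frac CM\sD_j+\frac{C\sqrt M}m\sD_j^a+\err=Cm^{-1/3}\big(\sD_j+m^{-1/2}\sD_j^a\big)+\err.
\end{equation}

\medskip\noindent\emph{Step 4: conclusion.} By Lemma \ref{lem:diff} and \eqref{eq:S2}, there is a constant $\beta\in(0,1)$ such that
\[
\beta m^{-1/2}\frac d{dt}\sH_j^a\le-4\beta m^{-1/2}\sD_j^a+\sD_j+Z_j+\err.
\]
Define
\[
G=\sum_je^{-|j|}\big(\sH_j+\beta m^{-1/2}\sH_j^a\big),\qquad
\sN=\sum_je^{-|j|}\big(\sD_j+\beta m^{-1/2}\sD_j^a\big).
\]
By \eqref{eq:S3}, $\sum_je^{-|j|}Z_j\le Cm^{-1/3}\sN+\err$. With \eqref{eq:S1} and \eqref{eq:S2} this gives $G\le CL^2m^{-1/3}\sN+\err$. Using Lemma \ref{lem:diff} for $\sH_j$ as well, we find for large $L$ that
\[
G'\le-2\sN+Cm^{-1/3}\sN+CL^{-2}G+\err\le-\sN+\err\le-cm^{1/3}L^{-2}G+\err.
\]
Since $G(0)\le L^C$, we get $G(T)\le L^C\exp(-c\gamma^2m^{1/3}\kappa)+\err$. For large $L$ the first term is also of the form $\err$. Finally, \eqref{eq:sand} gives $H(B(o,\bar R))\le Ce^{\bar R/L}G(T)\le e^{-\kappa}$.
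\end{proof}

\subsection{Iteration}
Call a block $z$ \emph{safe} in $\sigma$ if, for every $\sigma'$ that agrees with $\sigma$ on $B(z,R)$,
\[
\bbP_{\sigma'}(z\text{ is stuck at some time }t\le T)\le e^{-900\kappa}.
\]
This property depends only on the spins in $B(z,R)$. Sample those spins from $\pi$ and extend them in the worst possible way. Lemma \ref{lem:stable} and Markov's inequality then give
\begin{equation}\label{eq:safe}
\pi(z\text{ is unsafe})\le e^{-\kappa}.
\end{equation}
A block with no parent meeting $\Lambda$ is never stuck, so it is always safe.

Run the process from an arbitrary configuration. A \emph{point} $(z,i)\in\Z^2\times\Z_{\ge0}$ has time $i$ and level $[z]$, and it is safe if $z$ is safe in $\sigma(iT)$. For $i\ge1$, a \emph{step} from $(z,i)$ to $(y,i-1)$ has
\[
\text{type 1 if }y\in B(z,20R),\qquad\text{type 2 if }y\in B^-(z-50R(1,1),4020R).
\]
A step of type 1 changes the level by at most $10R$. A step of type 2 lowers it by between $100R$ and $2500R$. We give points the distance $\max(\|z-z'\|/(5000R),|i-i'|)$, so that every step has length one.

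We call $(z,i)$, $i\ge1$, an \emph{error} in either of two cases:
\begin{itemize}
\item it is unsafe, although for some $\alpha\in\{1,2\}$ all steps of type $\alpha$ from it lead to safe points;
\item $(z,i-1)$ is safe, but $z$ is stuck at some time in $[(i-1)T,iT]$.
\end{itemize}
Given the history up to time $(i-1)T$, an error at $(z,i)$ has probability at most $3e^{-\kappa/2}$. For the second case this is the definition of safety. For the first, apply Proposition \ref{prop:growth} with $(o,\bar R)=(z,R)$ if $\alpha=1$, and with $(o,\bar R)=(z-50R(1,1),201R)$ if $\alpha=2$. Its hypothesis holds by a union bound over safe blocks. Since $B(z,R)\subset B(o,\bar R)$, the bound follows from \eqref{eq:safe} and Pinsker's inequality.

By finite speed of propagation, the error event lies in an event of conditional probability at most $e^{-\kappa/3}$ that depends only on $\sigma((i-1)T)$ and on the clocks and coins in $B(z,L^3)$ during $((i-1)T,iT]$. Conditioning successively in time, we get
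\begin{equation}\label{eq:errors}
\bbP(\text{all points of }S\text{ are errors})\le e^{-\kappa|S|/3}
\end{equation}
whenever the points of $S$ have mutual distances greater than $L^3/2$.

Let $\Theta_0=L^3$ and $\Theta_{j+1}=10^92^j\Theta_j$. Let $\cE_0$ be the set of errors, and
\[
\cE_{j+1}=\{P\in\cE_j:\ \Theta_j<\operatorname{dist}(P,P')\le\Theta_{j+1}/10\text{ for some }P'\in\cE_j\}.
\]
By induction, $P\in\cE_j$ is witnessed by $2^j$ errors within distance $\Theta_j/9$ of $P$, with mutual distances greater than $\Theta_0/2$. The number $w_j$ of possible witness sets satisfies $w_0=1$ and $w_{j+1}\le CR^2\Theta_{j+1}^3w_j^2$, so $\log w_j\le C2^j\log L$. By \eqref{eq:errors}, for large $L$,
\begin{equation}\label{eq:Ej}
\bbP(P\in\cE_j)\le\exp(-2^j).
\end{equation}
A point is \emph{$j$-clean} if its distance from $\cE_i$ exceeds $1000\Theta_i$ for all $i<j$. The next lemma is deterministic.

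\begin{lemma}\label{lem:clean}
\emph{(i)} Let $P$ be unsafe and $j$-clean, with time at least $\Theta_j$ and distance more than $\Theta_j$ from $\cE_j$. For each $\alpha\in\{1,2\}$ there is a sequence of between $1$ and $\Theta_j$ steps from $P$ to an unsafe $j$-clean point, in which the proportion of steps not of type $\alpha$ is at most $10^{-3}(1-2^{-j})$.

\emph{(ii)} Let $n_0=1$ and $n_{j+1}=10^7R\Theta_j$. Consider a downward path of $n_j$ blocks, viewed as points with a common time. If its distance from $\cE_j$ exceeds $1000\Theta_j$, then it contains a $j$-clean point.
\end{lemma}

\begin{proof}
Both statements hold for $j=0$, the first by the definition of an error. Assume them for $j$, and write $\Theta=\Theta_j$.

(i) Call a sequence given by the statement for $j$ an \emph{$\alpha$-leg}. On average, a $1$-leg lowers the level by at most $13R$ per step, and a $2$-leg lowers it by at least $99R$ per step.

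Let $P$ satisfy the hypotheses for $j+1$, and let $X$ be the part of $\cE_j$ within distance $\Theta_{j+1}/20$ of $P$. Since $X$ misses $\cE_{j+1}$, its diameter is at most $\Theta$. We will take at most $\Theta_{j+1}/50$ steps, so we stay further than $1000\Theta$ from $\cE_j\setminus X$. We may thus append a leg of either type unless the current endpoint is within distance $\Theta$ of $X$. In that case we say that we are \emph{blocked}.

If $X=\emptyset$, follow $\alpha$-legs until at least $\Theta_{j+1}/100$ steps have been made. Otherwise let $i_0$ be the time of a point of $X$. Blocking can only occur at times within $2\Theta$ of $i_0$, and only after more than $999\Theta$ steps. So if the time of $P$ is at most $i_0+250\Theta$, we can follow $\alpha$-legs without being blocked.

In the remaining case, follow $\alpha$-legs to the first endpoint with time at most $i_0+250\Theta$. From there consider two continuations, one by $1$-legs and one by $2$-legs. If both were blocked, each would have made between $247\Theta$ and $252\Theta$ steps. Their final levels would then differ by at least $(99\cdot247-13\cdot252)R\Theta>7500R\Theta$. This is impossible for two points at distance at most $3\Theta$. So one continuation gets below time $i_0-2\Theta$, within $254\Theta$ steps. We follow it until then, and resume with $\alpha$-legs.

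Throughout, we stop at the first endpoint that comes after at least $\Theta_{j+1}/100$ steps and whose time differs from $i_0$ by more than $2000\Theta$. It is $(j+1)$-clean, and it is reached within $\Theta_{j+1}/100+5000\Theta\le\Theta_{j+1}/50$ steps. The detour raises the proportion of steps of the wrong type by at most $25400\,\Theta/\Theta_{j+1}\le10^{-3}2^{-j-1}$.

(ii) A downward path of $n_{j+1}$ blocks has diameter at most $8000\Theta$. The points of $\cE_j$ within distance $1000\Theta$ of it are not in $\cE_{j+1}$, so they form a set of diameter at most $\Theta$. The blocks of the path within distance $1000\Theta$ of this set have levels in an interval of length $6\cdot10^6R\Theta$. Levels decrease strictly along the path. Hence some subpath of $n_j$ blocks is further than $1000\Theta$ from $\cE_j$, and the statement for $j$ applies to it.
\end{proof}

\begin{proof}[Proof of the upper bound in case (a)]
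Fix $L$ large, and let $J=\lceil\log_2(20\log n)\rceil$, so that $\Theta_J=n^{o(1)}$. By \eqref{eq:Ej}, with probability $1-O(n^{-17})$ no point of $\cE_J$ has time at most $5n$. Assume that this event occurs.

Every $J$-clean point with time in $[n,4n]$ is then safe. Otherwise, repeated use of Lemma \ref{lem:clean}(i) with $\alpha=2$ would lead to an unsafe point whose level is lower by at least $99R(n-\Theta_J)$. But the levels of unsafe points lie in an interval of length $Cn$, and $R$ is large.

Suppose that $\rho_z>n^{1/4}$ at some time in $[iT,(i+1)T]$, with $n\le i\le2n$. At that time there is a downward path of $n_J$ stuck blocks. By Lemma \ref{lem:clean}(ii) it contains a block $y$ with $(y,i)$ $J$-clean. Then $(y,i)$ is safe and $(y,i+1)$ is not an error, so $y$ cannot be stuck. This contradiction shows that
\[
\nu_t\big(\max_z\rho_z>n^{1/4}\big)\le Cn^{-17},\qquad nT\le t\le2nT.
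\]
For these times, \eqref{eq:lsi} and \eqref{eq:H1} give $H(\Lambda)\le Cn^{1/2}D(\Lambda)+Cn^{-15}$. By \eqref{eq:flux},
\[
\frac d{dt}H(\Lambda)\le-4D(\Lambda)\le-cn^{-1/2}\big(H(\Lambda)-Cn^{-15}\big).
\]
Since always $H(\Lambda)\le Cn^2$, we get $H(\Lambda)=o(1)$ at time $2nT$, uniformly in $\nu$. By Pinsker's inequality, $\Tmix(\varepsilon)\le2Tn$ for large $n$.
\end{proof}

\section{Proof of Theorem \ref{th:cutoff}}

We use the coupling of \cite{C}, and the growth process and martingale of \cite{LS}. The improvement comes from the following lemma: from a typical equilibrium configuration, the whole box mixes in logarithmic time. It replaces the coarse graining and $L^2$ decorrelation used in \cite{LS}.

\begin{lemma}\label{lem:beta}
There is $u=C\log n$ such that $\beta(\sigma)=\sum_x\bbP_\sigma(\text{no legal ring at }x\text{ by time }u)$ satisfies
\[
\pi(\beta)\le n^{-4},\qquad\|\bbP_\sigma(\sigma(u)\in\cdot)-\pi\|_{\rm TV}\le\beta(\sigma).
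\]
\end{lemma}

\begin{proof}
The first bound follows from Lemma \ref{lem:rings}. For the second, modify $\sigma(u)$ by tossing a new coin at every site that has had no legal ring. Order the sites so that $\cC_x$ precedes $x$. The legal rings at $x$ are determined by the clocks and by the coins of earlier sites. Given these, the modified spin at $x$ is Bernoulli$(p)$. So the modified configuration has law $\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:cutoff}]
A \emph{chain} is a sequence of sites with $x_i\in\cC_{x_{i+1}}$. A set $S$ is \emph{closed} if $\cC_x\subset S$ for all $x\in S$. Given a trajectory $\sigma(\cdot)$ and a closed set $S(0)$, let $S(t)$ grow by adding $x$ at its first legal ring after $\cC_x\subset S(t)$. This growth is monotone in $S(0)$.

Let $S(0)=\emptyset$, and run all initial configurations with the same clocks and coins. By induction over the rings, all copies agree on $S(t)$, and the copy started from all ones has had no legal ring outside $S(t)$. So $S(t)$ fills $\Lambda$ exactly at time $\tau=\tau_n$, whatever $\sigma(0)$ is. It follows that
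\begin{equation}\label{eq:TV}
1-2\bbP(\tau\le t+u)-2n^{-4}\le\sup_\nu\|\nu_t-\pi\|_{\rm TV}\le\bbP(\tau>t).
\end{equation}
The upper bound is the coupling inequality. For the lower bound, the event $\{\beta\le1/2\}$ has $\pi$-probability at least $1-2n^{-4}$. If the copy started from all ones lies in it at time $t$, then $\tau\le t+u$ with conditional probability at least $1/2$. By \eqref{eq:TV} and Chebyshev's inequality, it remains to bound the mean and variance of $\tau$.

Let $\psi(S,\sigma)$ be the expected filling time from $S(0)=S$ and $\sigma(0)=\sigma$, and let $\bar\psi(S)=\pi(\psi(S,\cdot))$. Suppose that $S\subset S'$ are closed, and that chains in $S'\setminus S$ have at most $k$ sites. The time needed to cover $S'$ is the maximum over these chains of the times $\theta$ in Lemma \ref{lem:rings}. Hence
\begin{equation}\label{eq:cover}
\bbP_\pi(S'\not\subset S(t))\le n^dC^ke^{-ct}.
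\end{equation}
All chains have at most $dn$ sites, and some chain has at least $n$. So $n\le\bbE\tau\le Cn$ and $\bbE(\tau-Cn)_+^2\le1$. By monotonicity $\psi\le\bbE\tau\le Cn$. Then \eqref{eq:cover} and stationarity give
\begin{equation}\label{eq:lip}
0\le\bar\psi(S)-\bar\psi(S')\le C(k+\log n).
\end{equation}

Take $k=\lceil Cu\rceil$. Let $S^+$ be the closed set obtained by adding to $S$ every $x$ such that all chains in $\Lambda\setminus S$ ending at $x$ have at most $k$ sites. For every $\sigma$ we have $\bbP_\sigma(S(u)\not\subset S^+)\le n^d(eu/k)^k\le n^{-4}$. By monotonicity and the Markov property,
\[
\bbE_\sigma\psi(S^+,\sigma(u))-Cn^{-3}\le\psi(S,\sigma)\le u+\bbE_\sigma\psi(S,\sigma(u)).
\]
With Lemma \ref{lem:beta} and \eqref{eq:lip} this yields
\[
\max_S|\psi(S,\sigma)-\bar\psi(S)|\le Cu+Cn\min(\beta(\sigma),1).
\]
The right side has $L^2(\pi)$ norm at most $Cu$.

Now let $\sigma(\cdot)$ be stationary and $S(0)=\emptyset$. The Doob martingale of $\tau$ is $M_t=\min(t,\tau)+\psi(S(t),\sigma(t))$, and $M_0=\bbE\tau$. By \eqref{eq:lip}, the difference $\bar\psi(S(t))-\bar\psi(S(t+u))$ lies in $[0,Cu]$ except with probability $n^{-4}$, and it always lies in $[0,Cn]$. Therefore $\bbE(M_{t+u}-M_t)^2\le Cu^2$. Summing $\lceil Cn/u\rceil$ orthogonal increments,
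\[
\Var\tau\le Cnu+\bbE(\tau-Cn)_+^2\le Cn\log n.\qedhere
\]
\end{proof}

\end{document}
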